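\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tJ}{\widetilde{J}}
\newcommand{\tL}{\widetilde{L}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem*{ex*}{Example}

\title{Inflation and Symplectic Isotopy in Higher Dimensions}
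\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the tame inflation problem in every dimension: a taming class can be inflated along pseudoholomorphic hypersurfaces exactly as long as it restricts to a taming class on each of them. We deduce that, relative to an arrangement of submanifolds, deformation implies isotopy for all symplectic classes in the interior of an explicit cone. This can fail on the boundary of the cone. As an application, we show that symplectic balls in $\CC\PP^n$ which respect a linear flag, and ball packings of toric manifolds which respect the toric boundary, are isotopic to the standard ones.
\end{abstract}

\maketitle

\section*{Introduction}

Two symplectic forms on a closed manifold are \emph{isotopic} if they are joined by a path of cohomologous symplectic forms. A path along which the class may vary is a \emph{deformation}. In \cite{McD98}, D.~McDuff proved that on a large class of four-manifolds, including the rational and ruled ones, cohomologous forms joined by a deformation are isotopic. She concluded that spaces of symplectic ball embeddings in these manifolds are connected. The tool is \emph{inflation}, due to F.~Lalonde and McDuff \cite{Lal94,LM96}, which adds a multiple of the class of a symplectic surface to the class of the form. It is natural to ask how much of this theory survives in higher dimensions; see \cite{Sal13} for a survey of such uniqueness questions. Some hypothesis is certainly needed.

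\begin{ex*}[\cite{McD87}]
Let $M=S^2\times S^2\times T^2$ carry the product form $\omega$ for which each factor has area one. Set $\psi(z,w,\vartheta)=(z,R_{z,\vartheta_1}w,\vartheta)$, where $R_{z,\vartheta_1}$ is the rotation about $z$ through the angle $\vartheta_1$. Then $\omega$ and $\psi^*\omega$ are cohomologous and are joined by a deformation, but they are not isotopic.
\end{ex*}

The four-dimensional argument has two steps: one finds suitable submanifolds of codimension two, and one inflates along them. In higher dimensions a general almost complex structure has no complex hypersurfaces, so we regard them as part of the data. The second step then remains a problem. The usual construction starts from a connection on the normal bundle whose curvature is a multiple of the area form, and this has no analogue on a hypersurface of larger dimension. We solve this problem, with the optimal range of classes.

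Let $(M,J)$ be a closed almost complex manifold. A $2$-form $\omega$ \emph{tames} $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. We call a class in $H^2(M;\RR)$ \emph{tame} if it contains a closed form which tames $J$. A \emph{hypersurface} is a closed submanifold $D$ of real codimension two with $J(TD)=TD$, and $[D]$ denotes its Poincar\'e dual.

\begin{mainthm}\label{main:1}
Let $D_1,\ldots,D_m$ be hypersurfaces in $(M,J)$, let $a$ be a tame class, and let $t_1,\ldots,t_m\geq0$. Then $a+\sum t_k[D_k]$ is tame if and only if its restriction to every $D_k$ is tame.
\end{mainthm}

The structure $J$ is not perturbed, and the hypersurfaces may meet in any way. For one curve in a four-manifold this is the tame inflation lemma of McDuff \cite{McD01} and O.~Buse \cite{Bus11}, whose proof was completed by P.~Chakravarthy, J.~Payette and M.~Pinsonnault \cite{CPP}. Inflation along singular configurations in dimension four is treated in \cite{MO15}. In higher dimensions, the closest results known to us are those of \cite{LRZ} on ruled divisors in six-manifolds, and R.~Gompf's construction of taming forms from holomorphic maps \cite{Gom05}.

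Main Theorem \ref{main:1} lends itself to induction on the dimension. Consider a finite \emph{arrangement} $\D$ of oriented submanifolds of $M$, with $M$ itself as a member. Let $\N(\D)$ be the cone of classes which have nonnegative area on the two-dimensional members, and which on every other member are nonnegative combinations of the members of codimension two in it. A symplectic form is \emph{adapted} to $\D$ if it tames an almost complex structure making all members complex; see Definition \ref{def:arr}.

\begin{mainthm}\label{main:2}
Let $\cS$ be the space of adapted symplectic forms whose classes lie in the linear span of $\N(\D)$, and let $\cS_a$ be the subspace of forms of class $a$. If $a$ lies in the relative interior of $\N(\D)$, then the inclusion $\cS_a\to\cS$ is a weak homotopy equivalence. In particular, two forms of class $a$ which are joined by a deformation in $\cS$ are isotopic.
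\end{mainthm}

For the invariant subvarieties of a smooth projective toric variety, $\N(\D)$ is the nef cone, and the conditions on the classes hold automatically. The theorem is sharp: McDuff's forms are joined by a deformation adapted to an arrangement for which their class lies on the boundary of $\N(\D)$, see Example \ref{ex:sharp}.

We then turn to embeddings. For $n\geq2$, give $\CC\PP^n$ the Fubini--Study form with lines of area one, and let $L_k\cong\CC\PP^k$ be the span of the first $k+1$ coordinate points. Embeddings of closed balls, and the conditions imposed on them, are always assumed to extend to slightly larger balls.

\begin{mainthm}\label{main:3}
Let $\iota,\varphi\colon B\to M$ be symplectic embeddings as in one of the following two cases.
\begin{enumerate}
\item $M=\CC\PP^n$, $\iota$ is the standard embedding of a ball of capacity $c<1$, and $\varphi^{-1}(L_k)=\iota^{-1}(L_k)$ for $2\leq k<n$.
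\item $M$ is a closed symplectic toric manifold of dimension at least four, $\iota$ is an equivariant embedding of a disjoint union of balls, and $\varphi^{-1}(D)=\iota^{-1}(D)$ for every toric divisor $D$.
\end{enumerate}
Then $\varphi=\Psi\circ\iota$ for some Hamiltonian diffeomorphism $\Psi$ of $M$.
\end{mainthm}

For $n=2$ the condition in (1) is empty, and we recover a theorem of McDuff \cite{McD91}. For $n=3$ it involves a single hyperplane. We do not decide what happens for embeddings which satisfy no such condition.

Our proofs rest on D.~Sullivan's duality between taming forms and closed positive currents \cite{Sul76}. Section \ref{sec:cycles} recalls this duality and shows how such a current splits along a hypersurface. Main Theorem \ref{main:1} is derived in Section \ref{sec:inflation}. Section \ref{sec:arr} treats arrangements and Main Theorem \ref{main:2}, and Section \ref{sec:balls} contains the proof of Main Theorem \ref{main:3}.

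\section{Positive Cycles}\label{sec:cycles}

Throughout this section, $(M,J)$ is a closed almost complex manifold with a fixed $J$-invariant Riemannian metric. We first describe tame classes by duality, and then study the dual objects near a hypersurface. All manifolds and forms are smooth, and cohomology has real coefficients.

\subsection{Duality}

Let $SM$ be the unit tangent bundle. By a \emph{measure} we mean a finite nonnegative Borel measure $\mu$ on $SM$. For a $2$-form $\eta$ we set
\[
\mu(\eta)=\int_{SM}\eta(v,Jv)\,d\mu(v).
\]
For a Borel set $A\subset M$, let $\mu_A$ be the restriction of $\mu$ to the vectors based in $A$.

\begin{definition}
A measure $\mu$ is a \emph{cycle} if $\mu(d\gamma)=0$ for every $1$-form $\gamma$. It then pairs with any $a\in H^2(M)$, and we write $\langle a,\mu\rangle$ for the result. The class $a$ is \emph{nef} if $\langle a,\mu\rangle\geq0$ for all cycles $\mu$.
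\end{definition}

\begin{lemma}[cf.~\cite{Sul76}]\label{lem:HB}
Let $\Omega$ be a $2$-form and $\Gamma$ a vector space of $1$-forms. Exactly one of the following holds:
\begin{enumerate}
\item $\Omega+d\gamma$ tames $J$ for some $\gamma\in\Gamma$;
\item there is a measure $\mu\neq0$ with $\mu(\Omega)\leq0$ and $\mu(d\gamma)=0$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly the two statements exclude each other. View $2$-forms as functions on $SM$ by evaluating them on $(v,Jv)$. If (1) fails, the affine subspace $\Omega+d\Gamma$ of $C^0(SM)$ misses the open convex cone of positive functions. By the Hahn--Banach theorem, some continuous functional is positive on the cone and nonpositive on $\Omega+d\Gamma$. It vanishes on $d\Gamma$, since it is bounded above there, and by the Riesz theorem it is a measure.
\end{proof}

Thus a class is tame if and only if it is positive on all nonzero cycles. In particular, the sum of a tame class and a nef class is tame. Note also that a closed form $\eta$ with $\eta(v,Jv)\geq0$ for all $v$ represents a nef class.

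\subsection{Neighborhoods of Hypersurfaces}

Let $D\subset M$ be a hypersurface. Its orthogonal normal bundle $\pi\colon N\to D$ is a Hermitian line bundle. We identify a small closed disc bundle in $N$ with a neighborhood $U$ of $D$ by the exponential map. Let $r$ be the norm on $N$, put $u=\log r$, and let $\theta$ be the angular form of a unitary connection. If $w$ is the fiber coordinate of a local unitary frame, then
\begin{equation}\label{eq:local}
du=\re\frac{dw}{w},\qquad\theta=\im\frac{dw}{w}+\pi^*A
\end{equation}
for a local $1$-form $A$ on $D$. In particular, $d\theta$ extends to a smooth form $\kappa$ on $U$. For a unit vector $v$ based in $U\setminus D$, set
\[
q(v)=\bigl(du(v)^2+du(Jv)^2\bigr)^{1/2}.
\]

\begin{lemma}\label{lem:estimate}
There is a constant $C$ such that
\[
(du\wedge\theta)(v,Jv)\geq\tfrac12q(v)^2-C
\]
for all unit vectors $v$ based in $U\setminus D$.
\end{lemma}

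\begin{proof}
At points of $D$, the form $dw$ is the orthogonal projection to $N$ written in the chosen frame, so it is complex linear. Hence $dw\circ J-i\,dw=O(|w|)$. By \eqref{eq:local} and compactness, the form $\alpha=\theta+du\circ J$ is bounded on $U\setminus D$. Substituting $\theta=\alpha-du\circ J$ gives
\[
(du\wedge\theta)(v,Jv)=q(v)^2+du(v)\,\alpha(Jv)-du(Jv)\,\alpha(v).
\]
The last two terms are bounded by a constant multiple of $q(v)$, and the claim follows.
\end{proof}

\subsection{Splitting a Cycle}

The closedness assertion below is a version of the Skoda--El~Mir extension theorem \cite{ElM84}, which has been studied on almost complex manifolds in \cite{Elk10}. We give a direct proof, since the same estimate yields the positivity that we need.

\begin{prop}\label{prop:split}
Let $D$ be a hypersurface, and let $\mu$ be a measure such that $\mu(d\gamma)=0$ for all $1$-forms $\gamma$ vanishing near $D$.
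\begin{enumerate}
\item The measure $\mu_{M\setminus D}$ is a cycle, and $\langle[D],\mu_{M\setminus D}\rangle\geq0$.
\item If $\mu$ is a cycle, then $\mu_D$ is concentrated on $SD$ and is a cycle of $(D,J|_{TD})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth nondecreasing function $\chi$ on $\RR$ which equals $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. For large integers $j$, the function $\chi_j=\chi(u/j)$ extends smoothly to $M$, by $0$ on $D$ and by $1$ outside $U$. These functions converge pointwise to the characteristic function of $M\setminus D$. We have $d\chi_j=g_j\,du$ with $g_j\geq0$ and $\sup g_j=O(1/j)$. The form
\[
\tau_j=d\bigl((\chi_j-1)\theta\bigr)=g_j\,du\wedge\theta+(\chi_j-1)\kappa
\]
extends to a smooth closed form on $M$. It is supported in the interior of $U$ and has integral $2\pi$ over each fiber, so it represents $2\pi[D]$. By Lemma \ref{lem:estimate}, there is a constant $C'$ independent of $j$ such that, on unit vectors,
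\begin{equation}\label{eq:thom}
\tau_j(v,Jv)\geq\tfrac12g_jq^2-C'g_j-C'(1-\chi_j).
\end{equation}

The difference $\tau_j-\tau_l$ has the primitive $(\chi_j-\chi_l)\theta$, which vanishes near $D$. So $\mu(\tau_j)$ does not depend on $j$, and \eqref{eq:thom} shows that the integrals $\int g_jq^2\,d\mu$ are bounded.

Now let $\gamma$ be any $1$-form. As $\chi_j\gamma$ vanishes near $D$, we have
\[
\mu(\chi_j\,d\gamma)=-\mu(g_j\,du\wedge\gamma).
\]
The left side tends to $\mu_{M\setminus D}(d\gamma)$ by dominated convergence. The right side is bounded in absolute value by a constant times
\[
\int g_jq\,d\mu\leq\Bigl(\int g_jq^2\,d\mu\Bigr)^{1/2}\Bigl(\int g_j\,d\mu\Bigr)^{1/2}=O(j^{-1/2}).
\]
Thus $\mu_{M\setminus D}$ is a cycle. Integrating \eqref{eq:thom} against it gives
\[
2\pi\langle[D],\mu_{M\setminus D}\rangle\geq-C'\int(g_j+1-\chi_j)\,d\mu_{M\setminus D}.
\]
The right side tends to zero, which proves (1).

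If $\mu$ is a cycle, then so is $\mu_D=\mu-\mu_{M\setminus D}$. By \eqref{eq:local}, the form $r^2\theta$ is smooth across $D$. Let $\beta$ be a $1$-form on $M$ which agrees with it near $D$. For $v$ based in $D$ we have $d\beta(v,Jv)=2|v^\perp|^2$, where $v^\perp$ is the normal component of $v$. Since $\mu_D(d\beta)=0$, the measure $\mu_D$ is concentrated on $SD$. It is a cycle of $D$ because every $1$-form on $D$ extends to $M$.
\end{proof}

\section{Inflation}\label{sec:inflation}

We draw two consequences from Proposition \ref{prop:split}. The first concerns cohomology classes. The second lets us prescribe a taming form near a hypersurface, which we will need for blowing down.

\subsection{Tame and Nef Classes}

The restriction of a tame class to a hypersurface is obviously tame. Main Theorem \ref{main:1} is therefore contained in the following statement.

\begin{theorem}\label{thm:inflation}
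Let $D_1,\ldots,D_m$ be hypersurfaces in a closed almost complex manifold $(M,J)$, and let $b=a+\sum t_k[D_k]$ with all $t_k\geq0$.
\begin{enumerate}
\item If $a$ and all $b|_{D_k}$ are nef, then $b$ is nef.
\item If $a$ and all $b|_{D_k}$ are tame, then $b$ is tame.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be a cycle. For $k\geq1$, let $\mu_k$ be its restriction to $D_k\setminus(D_1\cup\cdots\cup D_{k-1})$, and let $\mu_0$ be its restriction to the complement of all the $D_k$. We apply Proposition \ref{prop:split} to $\mu$ and $D_1$, then to $\mu-\mu_1$ and $D_2$, and so on. This shows that $\mu_k$ is a cycle of $D_k$ for $k\geq1$, and that $\mu_0$ is a cycle of $M$. As $\mu_0$ has no mass over $D_k$, the same proposition gives $\langle[D_k],\mu_0\rangle\geq0$ for every $k$. Hence
\[
\langle b,\mu\rangle\geq\langle a,\mu_0\rangle+\sum_{k=1}^m\langle b|_{D_k},\mu_k\rangle.
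\]
In both cases all terms on the right are nonnegative. In case (2), one of them is positive unless $\mu=0$, and we conclude by Lemma \ref{lem:HB}.
\end{proof}

\begin{ex}
Let $\omega$ be a symplectic form taming $J$, and let $D$ be a hypersurface whose normal bundle has nef first Chern class. Then $[\omega]+t[D]$ is tame for all $t\geq0$. If $\dim M=4$ and $D$ is any connected hypersurface, the theorem gives the familiar range $\int_D\omega+t\,D\cdot D>0$.
\end{ex}

\subsection{Prescribing a Germ}

\begin{prop}\label{prop:germ}
Let $D$ be a hypersurface in $(M,J)$. Let $\Omega$ be a closed $2$-form on $M$ whose class is tame, and which tames $J$ on $TM|_D$. Then there is a $1$-form $\gamma$ vanishing near $D$ such that $\Omega+d\gamma$ tames $J$.
\end{prop}

\begin{proof}
Otherwise Lemma \ref{lem:HB} gives a measure $\mu\neq0$ which satisfies the hypothesis of Proposition \ref{prop:split} and has $\mu(\Omega)\leq0$. Since $\mu_{M\setminus D}$ is a cycle,
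\[
\mu(\Omega)=\mu_D(\Omega)+\langle[\Omega],\mu_{M\setminus D}\rangle.
\]
By our two assumptions on $\Omega$, each summand is positive unless the measure occurring in it is zero. This is a contradiction.
\end{proof}

\section{Arrangements}\label{sec:arr}

We now iterate Theorem \ref{thm:inflation}, much as one restricts to effective divisors in the proof of the Nakai--Moishezon criterion. This produces a cone of nef classes which does not depend on the almost complex structure. Main Theorem \ref{main:2} follows in Section \ref{sec:isotopy}, and Section \ref{sec:examples} gives examples.

\subsection{Adapted Structures}

\begin{definition}\label{def:arr}
An \emph{arrangement} on a closed connected manifold $M$ is a finite set $\D$ of closed connected oriented submanifolds of positive even dimension, with $M\in\D$. A \emph{facet} of $Y\in\D$ is a member of $\D$ which is contained in $Y$ with codimension two. The cone $\N(\D)\subset H^2(M)$ consists of the classes $a$ such that for every $Y\in\D$:
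\begin{enumerate}
\item if $\dim Y=2$, then $\int_Ya\geq0$;
\item if $\dim Y>2$, then $a|_Y$ is a nonnegative combination of the Poincar\'e duals in $Y$ of the facets of $Y$.
\end{enumerate}
An almost complex structure is \emph{adapted} if, for every $Y\in\D$, it preserves $TY$ and induces the given orientation. A symplectic form is \emph{adapted} if it tames an adapted almost complex structure.
\end{definition}

No transversality is required. We write $V$ for the linear span of $\N(\D)$.

\begin{prop}\label{prop:nakai}
Let $J$ be adapted to $\D$. Then every class in $\N(\D)$ is nef. If some class in $V$ is tame, then every class in the relative interior of $\N(\D)$ is tame.
\end{prop}

\begin{proof}
Let $a\in\N(\D)$. We show by induction on $\dim Y$ that $a|_Y$ is nef for all $Y\in\D$. If $\dim Y=2$, then $a|_Y$ contains a nonnegative multiple of an area form. Otherwise $a|_Y=0+\sum t_Z[Z]$, where $t_Z\geq0$ and $Z$ runs through the facets of $Y$. Each $a|_Z$ is nef by induction, so Theorem \ref{thm:inflation}(1) applies.

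Now let $a_0\in V$ be tame, and let $a$ lie in the relative interior. For small $\varepsilon>0$ we have $a-\varepsilon a_0\in\N(\D)$. So $a$ is the sum of a nef class and a tame class.
\end{proof}

To interpolate between adapted structures we use the Cayley transform, following an argument of B.~S\'evennec presented in \cite{Aud94}.

\begin{lemma}\label{lem:cayley}
Let $(W,\omega)$ be a symplectic vector space and $J_0$ a complex structure tamed by $\omega$. The map
\[
J\mapsto S=(J+J_0)^{-1}(J-J_0)
\]
identifies the complex structures tamed by $\omega$ with a convex set of endomorphisms containing $0$. A $J_0$-invariant subspace is preserved by $J$ if and only if it is preserved by $S$.
\end{lemma}

\begin{proof}
The sum $J+J_0$ is invertible, as $\omega(v,(J+J_0)v)>0$ for $v\neq0$. The identities $(J\pm J_0)J_0=\pm J(J\pm J_0)$ give $SJ_0=-J_0S$. Moreover, $1-S=2(J+J_0)^{-1}J_0$ is invertible and $J(1-S)=J_0(1+S)$. So the taming condition reads
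\begin{equation}\label{eq:cayley}
\omega\bigl((1-S)v,J_0(1+S)v\bigr)>0\qquad\text{for }v\neq0.
\end{equation}
Conversely, suppose that $S$ anticommutes with $J_0$ and satisfies \eqref{eq:cayley}. Then $1-S$ is invertible, and $J=(1-S)J_0(1-S)^{-1}$ is a tamed complex structure with transform $S$. The left side of \eqref{eq:cayley} is concave in $S$, since its quadratic part is $-\omega(Sv,J_0Sv)$. This proves convexity. The last claim is clear from the formulas for $S$ and $J$.
\end{proof}

\subsection{From Deformation to Isotopy}\label{sec:isotopy}

Recall that $\cS$ is the space of adapted symplectic forms with class in $V$, and that $\cS_a$ is the subspace of those with class $a$. All spaces carry the $C^\infty$-topology. Here again is Main Theorem \ref{main:2}.

\begin{theorem}\label{thm:isotopy}
If $a$ lies in the relative interior of $\N(\D)$, then $\cS_a\to\cS$ is a weak homotopy equivalence.
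\end{theorem}

\begin{proof}
As in \cite{McD01}, we compare spaces of forms with spaces of almost complex structures. We use the following fact. If $\cP$ is open in a product $X\times X'$ and all fibers of $\cP\to X$ are contractible, then $\cP\to X$ is a weak homotopy equivalence. Indeed, this projection is a Serre microfibration, and a Serre microfibration with weakly contractible fibers is a Serre fibration \cite[Lemma 2.2]{Wei05}.

Let $\cP$ be the space of pairs $(\omega,J)$, where $J$ is adapted and $\omega$ is a closed form with class in $V$ which tames $J$. Let $\cJ$ be its image under the second projection. Define $\cP_a$ and $\cJ_a$ in the same way, using forms of class $a$. Taming is an open condition. The fibers of $\cP\to\cJ$ are convex. The fibers of $\cP\to\cS$ are contractible, by Lemma \ref{lem:cayley} applied pointwise with $J_0$ an element of the fiber. The same holds for $\cP_a$. Hence the horizontal maps in the commutative diagram
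\[
\begin{array}{ccccc}
\cS_a&\longleftarrow&\cP_a&\longrightarrow&\cJ_a\\
\downarrow&&\downarrow&&\downarrow\\
\cS&\longleftarrow&\cP&\longrightarrow&\cJ
\end{array}
\]
are weak homotopy equivalences. By Proposition \ref{prop:nakai} we have $\cJ_a=\cJ$.
\end{proof}

\subsection{Toric and Projective Manifolds}\label{sec:examples}

Let $M$ be a smooth projective toric variety, and let $\D$ consist of its irreducible invariant subvarieties of positive dimension. We call $\D$ the \emph{toric arrangement}. A real class on $M$ lies in the usual nef cone, respectively the K\"ahler cone, exactly when it is nonnegative, respectively positive, on the invariant curves. A nef class on a smooth projective toric variety is a nonnegative combination of invariant divisors; see \cite[Chapter 6]{CLS} for these facts. Since every member of $\D$ is again toric, $\N(\D)$ is the usual nef cone and $V=H^2(M)$.

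\begin{cor}\label{cor:toric}
Two cohomologous symplectic forms which are joined by a deformation adapted to the toric arrangement are isotopic. Any form joined to a K\"ahler form by such a deformation is isotopic to an invariant K\"ahler form, and hence is toric.
\end{cor}

\begin{proof}
An adapted form is positive on the invariant curves, so its class lies in the interior of $\N(\D)$. The first claim thus follows from Theorem \ref{thm:isotopy}. For the second, note that the K\"ahler forms are adapted and form a convex set, and that every K\"ahler class contains an invariant form. Now apply the first claim and Moser's theorem.
\end{proof}

\begin{ex}
Let $M$ be any smooth projective variety of complex dimension $n\geq 2$, and let $A_1,\ldots,A_m$ be very ample classes spanning the real N\'eron--Severi space. Choose $n$ general divisors in each class. Let $\D$ consist of $M$ and the components of positive dimension of all intersections of these divisors. Then $\N(\D)$ contains every $A_i$, and $V$ is the N\'eron--Severi space. For suitable $A_i$, Theorem \ref{thm:isotopy} therefore applies to all classes in a given compact subset of the ample cone.
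\end{ex}

\begin{ex}[The boundary of the cone]\label{ex:sharp}
We return to the example in the introduction. Let $\sigma_1,\sigma_2,\sigma_3$ be the area forms of the three factors. Let $\D$ consist of $M$, the submanifolds
\[
D_1=\{w=z\},\qquad D_2=\{z=z_0\},\qquad D_3=\{\vartheta=0\},
\]
and their pairwise intersections, oriented by the product complex structure $J$. The $D_k$ have classes $[\sigma_1+\sigma_2]$, $[\sigma_1]$ and $[\sigma_3]$. Each of these classes restricts on each $D_k$ to a nonnegative multiple of a facet, so
\[
\N(\D)=\Bigl\{\textstyle\sum x_i[\sigma_i]\ \Big|\ x_1\geq x_2\geq0,\ x_3\geq0\Bigr\}.
\]
The class of $\omega$ lies on the boundary of this cone.

Since $\psi$ preserves each oriented member of $\D$, both $J$ and $\psi^*J$ are adapted. Put $\omega_K=\sigma_2+K(\sigma_1+\sigma_3)$. The projection $(z,w,\vartheta)\mapsto(z,\vartheta)$ is holomorphic for $\psi^*J$, and $\sigma_2$ is positive on its fibers. Hence $\omega_K$ tames $\psi^*J$ for large $K$. The polygonal path through $\omega$, $\omega_K$, $\psi^*\omega_K$, $\psi^*\omega$ then lies in $\cS$. Its endpoints are not isotopic by \cite{McD87}, so Theorem \ref{thm:isotopy} does not extend to the boundary.
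\end{ex}

\section{Embeddings of Balls}\label{sec:balls}

This section is devoted to Main Theorem \ref{main:3}. The outline is that of \cite{McD91,McD98}. We join the two embeddings through smaller balls, and blow up to obtain a deformation. We then correct its cohomology class and blow down again. The correction is where Sections \ref{sec:inflation} and \ref{sec:arr} enter.

\subsection{Shrinking the Balls}

We treat both cases together. In case (1) let $\D=\{L_2,\ldots,L_n\}$, and in case (2) let $\D$ be the toric arrangement. Let $\omega$ be the symplectic form and $J$ a compatible adapted complex structure; in case (2) it exists by Delzant's theorem \cite{Del88}.

Let $B(s)$ be obtained from $B$ by multiplying all capacities by $s$. Choose $1<s_1<s_2<s_3$ such that the embeddings and the hypotheses extend to $B(s_3)$. We identify $B(s_3)$ with its image under $\iota$. Each $Y\in\D$ then meets each ball in a coordinate subspace or not at all.

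\begin{lemma}\label{lem:shrink}
There are an isotopy $F_t$ of $M$ with $F_0=\mathrm{id}$ which preserves all members of $\D$, and a smooth function $t\mapsto\rho_t\in(0,1]$ with $\rho_0=\rho_1=1$, such that on $B(s_2)$ we have $F_1=\varphi$ and $F_t^*\omega=\rho_t^2\omega$.
\end{lemma}

\begin{proof}
We first join $\varphi$ to $\iota$ by embeddings $\varphi_t$ of $B(s_3)$ with $\varphi_t^*\omega=\rho_t^2\omega$ and $\varphi_t^{-1}(Y)=Y\cap B(s_3)$ for all $Y\in\D$. In case (2), $\varphi$ fixes the centers of the balls, as they are intersections of toric divisors. In case (1) we arrange this by a path in $U(3)$, which preserves all members of $\D$ and acts transitively on $L_2$.

Next we pass to $z\mapsto\varphi(\rho z)$ and let $\rho$ decrease to a small positive number. On each ball, the maps $z\mapsto\varphi(\lambda\rho z)/\lambda$ for $0<\lambda\leq1$ join this embedding to the linear map $\rho\,d\varphi(0)$. The symplectic map $d\varphi(0)$ preserves the given coordinate subspaces, and hence their symplectic complements. So it lies in $\Sp(4)\times\Sp(2)^{n-2}$ in case (1), and in $\Sp(2)^n$ in case (2). These groups are connected, and we join it to the identity. If $\rho$ is small enough, the images in these steps stay inside the respective balls. Finally we let $\rho$ increase to $1$.

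Reversing and reparametrizing gives a smooth path $\varphi_t$ from $\iota$ to $\varphi$. Its velocity field on $\varphi_t(B(s_3))$ is tangent to all members of $\D$. Cut this field off outside $\varphi_t(B(s_2))$, and let $F_t$ be its flow.
\end{proof}

The form $F_t^*\omega$ tames $F_t^*J$. On $B(s_2)$ it also tames the standard complex structure of $\CC^n$. Both structures preserve the tangent spaces of the members of $\D$. Take the Cayley transform of the second structure with respect to the first, and multiply it by a cutoff function. By Lemma \ref{lem:cayley}, this yields a smooth family of adapted structures $J_t$ which are tamed by $F_t^*\omega$ and are standard on $B(s_1)$.

We call a map \emph{radial} if on each ball it has the form $z\mapsto f(|z|)z/|z|$ with $f,f'>0$ for $z\neq0$. Such a map pulls the standard symplectic form back to
\begin{equation}\label{eq:radial}
ff'\,d|z|\wedge\alpha_0+\tfrac12f^2\,d\alpha_0,
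\end{equation}
where $\alpha_0$ is the standard contact form of the unit sphere. This form tames the standard complex structure.

Choose a radial vector field which equals $z$ on $B$ and is supported in the interior of $B(s_1)$. Let $Q_t$ be its flow at time $-\log\rho_t$, and set
\[
\omega_t=(F_tQ_t)^*\omega.
\]
Fix $\delta>0$ with $2\delta\leq\rho_t^2$ for all $t$. Then $\omega_t$ is cohomologous to $\omega$, tames $J_t$, and equals $\omega$ on $B(2\delta)$. Furthermore $Q_0=Q_1=\mathrm{id}$, so $\omega_0=\omega$, and $\omega_1=\omega$ on $B(s_2)$.

\subsection{Blowing Up}

Let $p\colon\tM\to M$ be the complex blowup of the centers, formed in the coordinates of the balls, and let $E$ be the exceptional divisor. The $J_t$ lift to structures $\tJ_t$ for which $p$ is holomorphic.

We use the description of symplectic blowups from \cite{MP94}. For $s\in[\delta,1]$, choose a smooth family of diffeomorphisms
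\[
R_s\colon\tM\setminus E\to M\setminus B(s)
\]
which agree with $p$ outside $B(s_1)$ and are radial inside. On a ball of $B$ of capacity $c$, we require $f(|z|)^2=|z|^2+sc/\pi$ near the center. By \eqref{eq:radial}, near the corresponding component of $E$ the form $R_s^*\omega$ is the sum of $p^*\omega$ and $sc$ times the pullback of the Fubini--Study form of $\CC\PP^{n-1}$. It therefore extends to a symplectic form $\Omega_s$ on $\tM$. This form tames $\tJ_0$, and near $E$ it tames every $\tJ_t$. In the same way,
\begin{equation}\label{eq:sides}
R_\delta^*\omega_t\text{ tames }\tJ_t,\qquad R_s^*\omega_1\text{ tames }\tJ_1.
\end{equation}

\begin{lemma}\label{lem:class}
For all $s\in[\delta,1]$ and $t\in[0,1]$, the class $[\Omega_s]$ is tame for $\tJ_t$.
\end{lemma}

\begin{proof}
In case (2), $(\tM,\Omega_s)$ is a symplectic toric manifold. Its toric arrangement consists of the proper transforms of the members of $\D$ and of the coordinate subspaces of positive dimension in $E$. The structure $\tJ_t$ is adapted to it, and has a tame class by \eqref{eq:sides}. Since $[\Omega_s]$ is a K\"ahler class of this toric variety, Proposition \ref{prop:nakai} applies.

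In case (1), $H^2(\tM)$ has the basis $h=p^*[\omega]$, $e=[E]$, and $[\Omega_s]=h-sce$. The class $h$ is nef, since $F_t^*\omega$ tames $J_t$ and $p$ is holomorphic. We claim that $h-e$ is nef on the proper transform $\tL_k$ of $L_k$ for all $k\geq2$.

By Gromov's theorem \cite{Gro85}, if an almost complex structure on $\CC\PP^2$ is tamed by the Fubini--Study form, then every point lies on an embedded holomorphic sphere in the class of a line. As $F_t$ restricts to an isotopy of $L_2$, this applies to $J_t$ on $L_2$. The proper transform of such a sphere through the center is a hypersurface in $\tL_2$ with class $h-e$, on which $h-e$ has degree zero. So $h-e$ is nef on $\tL_2$ by Theorem \ref{thm:inflation}(1). For $k>2$, the restriction of $h-e$ to $\tL_k$ is the class of the hypersurface $\tL_{k-1}$, and the same theorem proves the claim by induction.

Since $0<sc<1$, the class $h-sce$ lies in the interior of the cone spanned by the nef classes $h$ and $h-e$. It is thus the sum of a nef class and a small multiple of the tame class $[R_\delta^*\omega_t]$.
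\end{proof}

\subsection{Blowing Down}

\begin{proof}[Proof of Main Theorem \ref{main:3}]
Let $\cZ$ be the vector space of forms $d\gamma$ on $\tM$, where $\gamma$ vanishes near $E$. For $(s,t)$ in the rectangle $K=[\delta,1]\times[0,1]$, set
\[
\cZ_{s,t}=\{\eta\in\cZ\mid\Omega_s+\eta\text{ tames }\tJ_t\}.
\]
This set is convex. It is nonempty by Lemma \ref{lem:class} and Proposition \ref{prop:germ}, and each of its elements also lies in $\cZ_{s',t'}$ for $(s',t')$ near $(s,t)$.

The form $\omega_t-\omega$ is exact and vanishes on $B(2\delta)$, so it has a primitive vanishing there. Hence $\eta_t=R_\delta^*(\omega_t-\omega)$ lies in $\cZ$. We have $\eta_0=0$. We also have $\eta_1=R_s^*(\omega_1-\omega)$ for every $s$, because $\omega_1-\omega$ vanishes on $B(s_2)$. By \eqref{eq:sides}, it follows that $\eta_t\in\cZ_{s,t}$ on the three sides $s=\delta$, $t=0$ and $t=1$ of $K$, and hence near them. A finite partition of unity on $K$ now gives a smooth family $\eta_{s,t}\in\cZ_{s,t}$ which equals $\eta_t$ on these three sides. All its members vanish on one neighborhood of $E$.

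Extend $(R_s)_*\eta_{s,t}$ by zero over $B(s)$, and put
\[
\omega_{s,t}=\omega+(R_s)_*\eta_{s,t}.
\]
This is a smooth family of symplectic forms on $M$, all cohomologous to $\omega$. It satisfies
\[
\omega_{s,0}=\omega,\qquad\omega_{\delta,t}=\omega_t,\qquad\omega_{s,1}=\omega_1,\qquad\omega_{s,t}=\omega\ \text{ on }B(s).
\]

Choose a smooth family of primitives of $\partial_t\omega_{s,t}$. These are closed on $B(s)$. Integrate them along the rays of $B(s_1)$, cut the resulting functions off outside $B$, and subtract the differentials. We obtain a smooth family of primitives which vanish on $B(s)$. Moser's argument in the variable $t$ then gives a smooth family of diffeomorphisms $G_{s,t}$ with
\[
G_{s,0}=\mathrm{id},\qquad G_{s,t}^*\omega_{s,t}=\omega,\qquad G_{s,t}=\mathrm{id}\ \text{ on }B(s).
\]

Set $\Psi_{s,t}=F_tQ_tG_{s,t}$. On the sides $s=\delta$ and $t=1$ of $K$ we have $\omega_{s,t}=\omega_t$, so $\Psi_{s,t}$ preserves $\omega$ there. These two sides give a path of symplectomorphisms from $\Psi_{\delta,0}=\mathrm{id}$ to $\Psi=\Psi_{1,1}$. As $M$ is simply connected, $\Psi$ is Hamiltonian. On $B$ we have $\Psi=F_1=\varphi$.
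\end{proof}

\end{document}
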